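\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\newcommand{\re}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varphi}
\newcommand{\vrt}{\vartheta}
\newcommand{\mN}{\widetilde{\mathcal N}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\proofname}{{\bf Proof}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\title[Zero entropy without hyperbolicity.]
{A short proof that generic Ma\~n\'e sets have zero entropy.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

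\parskip +5pt

\begin{abstract}
Contreras showed that, for a $C^k$ generic potential, a hyperbolic Ma\~n\'e
set has zero topological entropy. We give a short proof, which needs no
hyperbolicity and also covers $k=\infty$.
\end{abstract}

\maketitle

\tableofcontents

Throughout, $M$ is a smooth closed connected riemannian manifold of dimension
$m$, and $\pi:TM\to M$ is the projection. We write $d$ for a riemannian
distance, both on $M$ and on $TM$. A $C^2$ function $L:TM\to\re$ is called a
{\it Tonelli Lagrangian} when $\partial^2_{vv}L$ is uniformly positive
definite. Its Euler-Lagrange flow $\vr_t$ is complete and of class $C^1$, and
it preserves the energy $E=v\cdot\partial_vL-L$.

For $\kappa\in\re$ and $x,y\in M$ consider
$$
\inf_\gamma\int_0^t\big[L(\gamma,\dot\gamma)+\kappa\big]\,ds,
$$
taken over all $t>0$ and all absolutely continuous $\gamma:[0,t]\to M$ from
$x$ to $y$. The {\it critical value} $c(L)$ is the supremum of those $\kappa$
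for which this infimum equals $-\infty$ for some $x,y$. For $\kappa=c(L)$ the
infimum is the {\it action potential} $\Phi_L(x,y)$. Curves defined on $\re$,
all of whose segments realize $\Phi_L$, are called {\it semi-static}. They
solve the Euler-Lagrange equation, and their velocity vectors form the
{\it Ma\~n\'e set} $\mN(L)$. Thus
\begin{equation}\label{semi}
\forall\theta\in\mN(L)\quad\forall t>0\qquad
\int_0^t\big[L+c(L)\big](\vr_s\theta)\,ds=\Phi_L(\pi\theta,\pi\vr_t\theta).
\end{equation}

The Ma\~n\'e set is {\it hyperbolic} when, over it, the tangent space
$\ker dE$ to the energy level has a continuous invariant splitting
$E^s\oplus\langle\frac d{dt}\vr_t\rangle\oplus E^u$, with $E^s$ uniformly
contracted in forward time and $E^u$ in backward time. Given a Tonelli
Lagrangian $L_0$, we denote by $\cH^k(L_0)$ the set of potentials
$\phi\in C^k(M,\re)$ for which $\mN(L_0+\phi)$ is hyperbolic. Our result is

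\begin{MainThm}\label{TA}
Let $L_0$ be a Tonelli Lagrangian and $2\le k\le\infty$. There is a dense
$G_\delta$ set $\cG\subset C^k(M,\re)$ such that for every $\phi\in\cG$ the
flow of $L_0+\phi$ on $\mN(L_0+\phi)$ has zero topological entropy.
\end{MainThm}

The set $\cH^k(L_0)$ is open; the standard argument is recalled in
Appendix~\ref{AH}. Hence $\cG\cap\cH^k(L_0)$ is residual in $\cH^k(L_0)$, and
we recover the main theorem of \cite{Co}:

\begin{MainCor}[Contreras]\label{CB}
For $k\ge2$, the set $\mN(L_0+\phi)$ has zero topological entropy for all
$\phi$ in a residual subset of $\cH^k(L_0)$.
\end{MainCor}

The proof of Corollary~\ref{CB} in \cite{Co}, see also \cite{Co14}, runs
parallel to that of Morris \cite{Mo} for maximizing measures on subshifts of
finite type. The method of Bressaud and Quas \cite{BQ} gives a short periodic
orbit very near the Aubry set, and a perturbation drives the minimizing
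measures towards it. In \cite{Co} this takes Markov partitions, shadowing,
structural stability, uniform h-expansivity and the semicontinuity of the
entropy. For $k=2$, Contreras \cite{Co2} proves more: on an open and dense
subset of $\cH^2(L_0)$ the Ma\~n\'e set is a periodic orbit or a fixed point.
That proof also rests on \cite{BQ} and on shadowing. The recent proof by Hao,
Koval and Li \cite{HKL} that zero entropy is prevalent on subshifts of finite
type uses \cite{BQ} as well. We have not found Theorem~\ref{TA} in the
literature.

Our proof uses none of these tools, and no periodic orbits. It has three
steps. In section~\ref{S2} we maximize a function of finitely many variables
to show that, generically, the critical value has very small second
differences in the directions of a family of bump functions. In
section~\ref{S3} we deduce that the integrals of these bumps along a typical
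orbit segment are almost determined by the two endpoints of the segment. So
the endpoints tell which places the segment visits. In section~\ref{S4} we
observe that few orbit segments can visit the same places. Besides the basic
properties of $\Phi_L$ and $\mN(L)$, the proof of Theorem~\ref{TA} quotes only
Mather's graph theorem, the variational principle and Katok's entropy formula.
They are stated in section~\ref{S1} and Appendix~\ref{AE}.

Each step has precedents. Generic properties of minimizing measures were
derived from the convex analysis of the minimal action by Ma\~n\'e \cite{Ma6}
and by Bernard and Contreras \cite{BC}. The quadratic penalty in
section~\ref{S2} is the usual device of smooth variational principles
\cite{BP}. Inequality \eqref{mean} is in the spirit of Evans and Gomes
\cite{EG}, who bound integrals against a Mather measure by increments of the
effective Hamiltonian. Counting words through the symbols they contain is an
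idea of \cite{BQ}. The principle that, for a typical potential, nearly optimal
orbits share their word frequencies is used for periodic orbits in \cite{HKL}.
The coding in section~\ref{S4}, by pointers into a reference orbit, is
familiar from data compression \cite{OW}.

\section{The Ma\~n\'e set.}\label{S1}

We use the following classical facts. For the first two see Ma\~n\'e
\cite{Ma7}, with proofs in \cite{CDI} and \cite{CI}. The third is Mather's
graph theorem \cite[Theorem~2]{Mat}; see also
\cite[Theorems IV and VI]{Ma7}.

\begin{Theorem}[Ma\~n\'e, Mather]\label{basic}
Let $L$ be a Tonelli Lagrangian.
\begin{enumerate}[(a)]
\item $c(L)$ and $\Phi_L$ are finite, $\Phi_L(x,x)=0$ and
$\Phi_L(x,z)\le\Phi_L(x,y)+\Phi_L(y,z)$. The set $\mN(L)$ is compact and
invariant.
\item The minimum of $\int L\,d\nu$ over the $\vr_t$-invariant Borel
probabilities $\nu$ is $-c(L)$.
\item If $\nu$ attains this minimum, then $\pi|_{\supp\nu}$ is injective and
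its inverse is Lipschitz.
\end{enumerate}
\end{Theorem}

By its definition $c(L)$ is non-increasing in $L$, and $c(L+a)=c(L)-a$ for a
constant $a$. Therefore, for every potential $\eta$,
\begin{equation}\label{lipc}
|c(L+\eta)-c(L)|\le\Vert\eta\Vert_{C^0}.
\end{equation}
Let $B=B(L):=2+\max_{|v|\le1}|L(x,v)+c(L)|$. If $\Vert\eta\Vert_{C^0}\le1$,
then \eqref{lipc} and a minimal geodesic of unit speed give
$\Phi_{L+\eta}(x,y)\le B\,d(x,y)$. By the triangle inequality,
\begin{equation}\label{lipP}
|\Phi_{L+\eta}(x,y)-\Phi_{L+\eta}(x',y')|\le B\,\big[d(x,x')+d(y,y')\big].
\end{equation}

Let $f:=\vr_1$ be the time one map of the flow of $L$.

\begin{Lemma}\label{LK}
Let $\mu$ be an $f$-invariant Borel probability on $\mN(L)$. Then for every
integer $T\ge1$
\begin{equation}\label{zero}
\int\!\!\int_0^T\big[L+c(L)\big](\vr_s\theta)\,ds\,d\mu(\theta)=0.
\end{equation}
Moreover, there is a compact $\vr_t$-invariant set $K\subset\mN(L)$ with
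$\mu(K)=1$ such that $\pi|_K$ is injective with a Lipschitz inverse.
\end{Lemma}

\begin{proof}
The probability $\nu:=\int_0^1(\vr_s)_*\mu\,ds$ is invariant under the flow,
and the left side of \eqref{zero} equals $T\int[L+c(L)]\,d\nu$. By
\eqref{semi} it is bounded independently of $T$, so it vanishes. Thus
Theorem~\ref{basic}(c) applies to $K:=\supp\nu$. Since $K$ is invariant,
$\mu(K)=\nu(K)=1$.
\end{proof}

\section{Second differences of the critical value.}\label{S2}

To each large integer $n$ we attach a radius, a precision and a time:
\begin{equation}\label{scales}
r:=e^{-n^2},\qquad \e:=e^{-n^3},\qquad T:=n^4.
\end{equation}
Their dependence on $n$ is left implicit. All that matters in this choice is
the ordering $\log T\ll n\ll\log\frac1r\ll\log\frac1\e\ll T$.

There is $A>0$ such that for every $0<\rho\le1$ the manifold $M$ has a Borel
partition into at most $A\rho^{-m}$ cells of diameter $\le\rho$. Take $\rho=r$
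and choose a point in each cell. This gives a set $P_n\subset M$, with
$N:=\#P_n\le Ar^{-m}$, such that every point of $M$ is within $r$ of $P_n$.

Fix a smooth $\chi:\re\to[0,1]$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on
$[3,\infty)$, and put
$$
\psi_p(x):=\chi\big(d(x,p)/r\big),\qquad p\in P_n.
$$
We only consider $n$ so large that $3r$ is less than half the injectivity
radius. In normal coordinates at $p$ we have $\psi_p(v)=\chi(|v|/r)$. Hence
$\psi_p$ is smooth and $\Vert\psi_p\Vert_{C^j}\le C_j\,r^{-j}$ for every $j$,
with $C_j$ independent of $n$ and $p$. Define
\begin{align*}
\Delta(L,\eta)&:=c(L+\eta)+c(L-\eta)-2\,c(L),\\
\cU_n&:=\{\,\phi\in C^k(M,\re)\;|\;\forall p\in P_n\quad
\Delta(L_0+\phi,\,\e^2\psi_p)<3\,\e^3\,\},\\
\cG&:=\{\,\phi\in C^k(M,\re)\;|\;\phi\in\cU_n
\text{ for infinitely many }n\,\}.
\end{align*}

\begin{Proposition}\label{Pgen}
$\cG$ is a dense $G_\delta$ subset of $C^k(M,\re)$.
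\end{Proposition}

\begin{proof}
By \eqref{lipc} each $\cU_n$ is open, and
$\cG=\bigcap_\ell\bigcup_{n\ge\ell}\cU_n$. By Baire's theorem it suffices to
find, for a given $\phi\in C^k(M,\re)$, functions $\eta_n\to0$ in $C^\infty$
with $\phi+\eta_n\in\cU_n$.

On $\re^{P_n}$, with the euclidean norm and the standard basis $(e_p)$,
consider
$$
F(a):=c\Big(L_0+\phi+\sum_{p}a_p\psi_p\Big)-\frac{|a|^2}\e .
$$
By \eqref{lipc}, $F$ is continuous and $F(a)\le F(0)+\sqrt N\,|a|-|a|^2/\e$.
So $F$ attains its maximum at some $a$ with $|a|\le\e\sqrt N$. Let
$\eta_n:=\sum_pa_p\psi_p$. For every $p\in P_n$,
$$
0\ge F(a+\e^2e_p)+F(a-\e^2e_p)-2F(a)
=\Delta(L_0+\phi+\eta_n,\,\e^2\psi_p)-2\,\e^3 .
$$
Hence $\phi+\eta_n\in\cU_n$. Finally $\sum_p|a_p|\le N\e$, so for every $j$
\[
\Vert\eta_n\Vert_{C^j}\le C_j\,r^{-j}N\e
\le A\,C_j\,e^{(j+m)n^2-n^3}\longrightarrow0. \qedhere
\]
\end{proof}

\section{Approximation by orbit segments.}\label{S3}

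In this section and the next we fix $\phi\in C^k(M,\re)$ and write
$L:=L_0+\phi$. The flow $\vr_t$ is always that of $L$; we never use the flow
of a perturbation of $L$. Let $\mu$ and $K$ be as in Lemma~\ref{LK}. Define
the {\it tube} of $\theta\in K$ as the closed set
$$
W_n(\theta):=\{\,\vrt\in K\;|\;\forall s\in[0,T]\;\;\exists s'\in[0,T]\quad
d(\pi\vr_s\vrt,\pi\vr_{s'}\theta)\le4r\,\}.
$$
No relation between the times $s$ and $s'$ is required.

\begin{Proposition}\label{Ptube}
If $n$ is large enough and $\phi\in\cU_n$, then there are at most
$A^2\e^{-6m}$ tubes $W_n(\theta)$ whose union has $\mu$-measure at least
$\frac12$.
\end{Proposition}

\begin{proof}
{\it Step 1.} {\sl Most segments almost minimize the perturbed actions.}

For $\eta\in C^\infty(M,\re)$ and $\theta\in K$ let
$$
D_\eta(\theta):=\int_0^T\big[L+\eta+c(L+\eta)\big](\vr_s\theta)\,ds
-\Phi_{L+\eta}(\pi\theta,\pi\vr_T\theta).
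$$
Then $D_\eta\ge0$ by the definition of $\Phi_{L+\eta}$, and $D_0=0$ by
\eqref{semi}. Fix $z\in M$ and let $u:=\Phi_{L+\eta}(z,\cdot)$. The triangle
inequality and the invariance of $\mu$ under $\vr_T=f^T$ give
$$
\int\Phi_{L+\eta}(\pi\theta,\pi\vr_T\theta)\,d\mu
\ge\int\big[u(\pi\vr_T\theta)-u(\pi\theta)\big]\,d\mu=0,
$$
and the same holds for $-\eta$. The integrands in $D_\eta$ and $D_{-\eta}$ add
up to $2[L+c(L)]+\Delta(L,\eta)$. Using \eqref{zero} we get
\begin{equation}\label{mean}
\int D_\eta\,d\mu\le\int(D_\eta+D_{-\eta})\,d\mu\le T\,\Delta(L,\eta).
\end{equation}
Write $D_p:=D_{\e^2\psi_p}$. Since $\phi\in\cU_n$, we have
$\int\sum_pD_p\,d\mu\le3NT\e^3$. By Markov's inequality the set
$$
G:=\Big\{\,\theta\in K\;\Big|\;\sum_{p\in P_n}D_p(\theta)\le6NT\e^3\,\Big\}
$$
has measure $\mu(G)\ge\frac12$.

{\it Step 2.} {\sl On $G$, the endpoints almost determine the integrals of the
bumps.}

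Let $S_p(\theta):=\int_0^T\psi_p(\pi\vr_s\theta)\,ds$. Subtracting $D_0=0$
from $D_p$ we find
\begin{equation}\label{key}
\e^2S_p(\theta)=D_p(\theta)
+\big(\Phi_{L+\e^2\psi_p}-\Phi_L\big)(\pi\theta,\pi\vr_T\theta)
-T\big[c(L+\e^2\psi_p)-c(L)\big].
\end{equation}
Partition $M$ into at most $A\e^{-3m}$ cells of diameter $\le\e^3$. Sort the
points $\theta\in G$ into classes according to the cell of $\pi\theta$ and the
cell of $\pi\vr_T\theta$. There are at most $A^2\e^{-6m}$ classes.

Let $V\ge1$ be a bound for the speed on $\mN(L)$, and let $\theta,\vrt$ belong
to the same class. The last term of \eqref{key} is constant. The first one
lies in $[0,6NT\e^3]$, and by \eqref{lipP} the values of the second one at
$\theta$ and $\vrt$ differ by at most $4B\e^3$. Therefore
\begin{equation}\label{close}
\forall p\in P_n\qquad |S_p(\theta)-S_p(\vrt)|\le(6NT+4B)\,\e<r/V .
\end{equation}
The last inequality holds for large $n$, by \eqref{scales} and
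$N\le Ar^{-m}$.

{\it Step 3.} {\sl Each class lies in a tube.}

Let $\theta,\vrt$ belong to the same class and let $s\in[0,T]$. Choose
$p\in P_n$ within $r$ of $\pi\vr_s\vrt$. Then $\psi_p(\pi\vr_t\vrt)=1$
whenever $|t-s|\le r/V$, so $S_p(\vrt)\ge r/V$. By \eqref{close},
$S_p(\theta)>0$. Thus for some $s'\in[0,T]$ the point $\pi\vr_{s'}\theta$ is
within $3r$ of $p$, and hence within $4r$ of $\pi\vr_s\vrt$. This shows that
$\vrt\in W_n(\theta)$. Choosing one $\theta$ in each class, we cover $G$.
\end{proof}

\section{Small entropy inside the tubes.}\label{S4}

On $K$ consider the distance
$d_T(\theta,\vrt):=\max_{0\le j<T}d(f^j\theta,f^j\vrt)$.

\begin{Lemma}\label{Lcount}
For every $\delta>0$ there is an integer $q\ge1$ such that, for all large $n$,
each tube $W_n(\theta)$ is covered by at most $(qT+1)^{T/n}$ balls of radius
$\delta$ for $d_T$.
\end{Lemma}

\begin{proof}
Let $\lambda\ge1$ be a Lipschitz constant for both $f|_K$ and $(\pi|_K)^{-1}$.
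Then
\begin{equation}\label{grow}
\forall\xi,\xi'\in K\quad\forall j=0,\dots,n-1\qquad
d(f^j\xi,f^j\xi')\le\lambda^n\,d(\pi\xi,\pi\xi').
\end{equation}
Choose $q$ such that $d(\vr_s\xi,\xi)<\delta/4$ for $\xi\in K$ and
$|s|\le1/q$. Since $r=e^{-n^2}$, we have $4r\lambda^n<\delta/4$ for large $n$.

Given $\vrt\in W_n(\theta)$, cut its orbit segment into $T/n=n^3$ blocks of
length $n$. For each $0\le i<T/n$ choose $s_i\in[0,T]$ with
$d(\pi f^{in}\vrt,\pi\vr_{s_i}\theta)\le4r$, and round it down to a multiple
$\sigma_i$ of $1/q$. By \eqref{grow}, for $0\le j<n$,
$$
d(f^{in+j}\vrt,\vr_{\sigma_i+j}\theta)
\le4r\lambda^n+d(\vr_{s_i+j}\theta,\vr_{\sigma_i+j}\theta)<\delta/2 .
$$
So two points of $W_n(\theta)$ with the same list $(\sigma_i)$ are at
$d_T$-distance less than $\delta$. There are at most $(qT+1)^{T/n}$ lists.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{TA}]
Let $\cG$ be the set in Proposition~\ref{Pgen}, let $\phi\in\cG$ and
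$L=L_0+\phi$. By Theorem~\ref{VP} it suffices to show that $h_\mu(f)=0$ for
every $f$-invariant ergodic probability $\mu$ on $\mN(L)$.

Take $K$ from Lemma~\ref{LK} and fix $\delta>0$. Let $R_\mu(T,\delta)$ be the
least number of $d_T$-balls of radius $\delta$ in $K$ whose union has measure
at least $\frac12$. There are infinitely many $n$ with $\phi\in\cU_n$. For the
large ones, Proposition~\ref{Ptube} and Lemma~\ref{Lcount} give
$R_\mu(T,\delta)\le A^2\e^{-6m}(qT+1)^{T/n}$, that is,
$$
\frac1T\log R_\mu(T,\delta)\le
\frac{2\log A+6m\,n^3}{n^4}+\frac{\log(q\,n^4+1)}n .
$$
The right side tends to $0$ as $n\to\infty$. Since $\delta$ is arbitrary,
Theorem~\ref{Katok} gives $h_\mu(f)=0$.
\end{proof}

\appendix

\section{Entropy.}\label{AE}

The topological entropy of a flow is that of its time one map. In the two
statements below, $f$ is a homeomorphism of a compact metric space.

\begin{Theorem}[Variational principle {\cite[Corollary~8.6.1]{Wa}}]\label{VP}
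The topological entropy of $f$ is the supremum of $h_\mu(f)$ over the
$f$-invariant ergodic Borel probabilities $\mu$.
\end{Theorem}

\begin{Theorem}[Katok {\cite[Theorem~1.1]{Ka}}]\label{Katok}
Let $\mu$ be an $f$-invariant ergodic Borel probability, and define $d_T$ and
$R_\mu(T,\delta)$, for all integers $T\ge1$, as in section~\ref{S4}. Then
$$
h_\mu(f)=\lim_{\delta\to0}\;\liminf_{T\to\infty}\;
\frac1T\log R_\mu(T,\delta).
$$
\end{Theorem}

\section{Persistence of hyperbolicity.}\label{AH}

The openness of $\cH^k(L_0)$ serves only to restrict Theorem~\ref{TA} to that
set. It follows from two known results.
\begin{enumerate}[(i)]
\item Every neighbourhood of $\mN(L)$ contains $\mN(L+\eta)$ for all $\eta$
near $0$ in $C^k(M,\re)$ \cite[Lemma~5.2]{CP}.
\item A compact hyperbolic set of a $C^1$ vector field $X$ has a neighbourhood
$U$ such that, for $Y$ close to $X$ in the $C^1$ topology, every compact
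$Y$-invariant subset of $U$ is hyperbolic \cite[Proposition~5.1.8]{FH}.
\end{enumerate}

\begin{Lemma}
$\cH^k(L_0)$ is open in $C^k(M,\re)$.
\end{Lemma}

\begin{proof}
Let $L=L_0+\phi$ with $\phi\in\cH^k(L_0)$. The rank of $E^s\oplus E^u$ is $2m$
at the fixed points of the flow, where $dE=0$, and $2m-2$ elsewhere. So
$\mN(L)$ is the disjoint union of a finite set $Z$ of hyperbolic fixed points
and a compact hyperbolic set $\Lambda$ without fixed points. Either may be
empty.

Pass to $T^*M$ by the Legendre transform, a $C^1$ diffeomorphism which does
not depend on the potential. If $H$ is the Hamiltonian of $L$, the critical
level of $L+\eta$ is the zero set $\Sigma_\eta$ of $H_\eta:=H-\eta-c(L+\eta)$.
By \eqref{lipc}, $H_\eta\to H_0$ in $C^2$ as $\eta\to0$.

For small $\eta$, the only orbits of $H_\eta$ that stay near $Z$ are the
continuations of these hyperbolic fixed points. Near $\Lambda$ we have
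$dH_0\ne0$. There the implicit function theorem, along a smooth vector field
transverse to $\Sigma_0$, parametrizes $\Sigma_\eta$ by a fixed neighbourhood
of $\Lambda$ in $\Sigma_0$, through embeddings which converge in $C^2$ to the
inclusion. The pulled back Hamiltonian vector fields converge in $C^1$. By
(ii), the compact invariant subsets of $\Sigma_\eta$ near $\Lambda$ are
hyperbolic. By (i), $\mN(L+\eta)$ lies near $Z\cup\Lambda$ for small $\eta$,
and hence it is hyperbolic.
\end{proof}

\end{document}
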